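\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage[textheight=22cm,textwidth=14cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\su}{\mathsf u}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\var}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[The sharp Poincar\'e inequality with drift]{The sharp Poincar\'e inequality for H\"ormander vector fields with drift}
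\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Poincar\'e inequality with the critical Sobolev exponent for sub-solutions of equations built on arbitrary smooth H\"ormander vector fields with drift. It includes the strong-type endpoint $p=1$, and it has a counterpart for fractional diffusion. It holds between the compact subsets of two open sets if and only if every point of the second can be reached from every point of the first. In the local case we deduce scale-invariant Harnack inequalities for measurable coefficients.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The question at hand}

We study equations
\begin{equation}\label{eq:main}
X_0f+\cD^*(A\,\cD f)=0,
\end{equation}
where $X_0$ is a vector field, $\cD$ is a possibly fractional gradient along some of the directions, and $A$ is bounded and measurable. For homogeneous Kolmogorov operators, Anceschi, Dietert, Guerand, Loher, Mouhot and Rebucci \cite[Theorem~3]{ADGLMR}, building on \cite{GM,NZ}, proved that non-negative sub-solutions satisfy
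\begin{equation}\label{eq:old}
\int_{Q^+}\Big(f-\fint_{Q^-}f\Big)_+\lesssim\int_\Omega|\cD f|.
\end{equation}
Here the cylinder $Q^+$ lies in the future of the cylinder $Q^-$, and $\Omega$ is large enough. We ask for which vector fields, which sets and which exponents such an inequality holds. We show that H\"ormander's condition is enough, that the admissible sets are characterised by reachability, and that the $L^1$ norm on the left can be replaced by the $L^{Q/(Q-1)}$ norm, where $Q$ is the homogeneous dimension.

The closest results are the following. For Kolmogorov operators, Dietert, Mouhot, Niebel and Zacher \cite{DMNZ} constructed critical trajectories. They obtained the critical $L^2$ Sobolev inequality and sharp forms of the Harnack inequality of \cite{GIMV}. Critical embeddings for $\partial_t+v\cdot\nabla_x$ with $1<p<\infty$ are in \cite{AN,DNZ}. Anceschi, Guerand and Isernia \cite{AGI} extended \eqref{eq:old} to $L^p$, for $1<p\le2$ and slightly beyond, for solutions of nonlinear equations with homogeneous Kolmogorov drift. For more general vector fields, Dietert and Hirsch \cite{DH} proved a supremum bound and a measure-to-pointwise estimate at unit scale, under hypotheses on the smooth operator and on cut-off functions. Citti, Manfredini and Sire \cite{CMS} treat H\"older continuity for a general class of H\"ormander-type operators by an elliptic Moser iteration. Without drift, the general Poincar\'e inequality is due to Jerison \cite{J}; see \cite{FLW} for sharp exponents.

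Theorem~\ref{thm:poincare} below is the analogue of these last results in the presence of a drift. To our knowledge its endpoint $p=1$ is new already for $X_0=\partial_t+v\cdot\nabla_x$.

\subsection{Examples of equations}

The operators of \cite{ADGLMR} have the variables $x^{(i)}\in\R^{d_i}$, $0\le i\le\kappa$, with $\kappa\ge1$ and $v=x^{(0)}$, and
\begin{equation}\label{eq:kolmo}
X_0=\partial_t+\sum_{i=1}^\kappa(\mathsf B_ix^{(i-1)})\cdot\nabla_{x^{(i)}},\qquad
\cD=\nabla_v\ \text{ or }\ (-\Delta_v)^{\beta/2},
\end{equation}
with surjective matrices $\mathsf B_i$. We also allow any linear drift satisfying Kalman's rank condition, nonlinear drifts such as $\partial_t+\cos v\,\partial_x+\sin v\,\partial_y$, and, in the local case, stationary equations and non-commuting diffusion directions.

A useful example is $X_0=\partial_t+v^2\partial_x$ with $\cD=\partial_v$. The function $\one_{\{x<0\}}$ is a sub-solution with $\cD f=0$. So \eqref{eq:old} fails for cylinders centred on the time axis, however large $\Omega$ is. The position of the two sets has to be adapted to the vector fields.

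\subsection{General assumptions (H)}

Let $\Omega\subset\R^N$ be open, with $N\ge2$; time, if present, is one of the $N$ variables. Let $X_0,\dots,X_m$ be smooth real vector fields which, together with their iterated commutators, span $\R^N$ at every point. We write $X=(X_1,\dots,X_m)$ and $X^*F=\sum_{i\ge1}X_i^*F_i$, with adjoints for the Lebesgue measure. There are two cases.

In the \emph{local case} we put $\beta=1$ and $\cD=X$, and assume nothing more.

In the \emph{non-local case}, $\beta\in(0,1)$ and $\Omega=\Omega'\times\R^m$ with $\dim\Omega'\ge2$. With $z=(z',v)$ we assume that $X_i=\partial_{v_i}$ and that the $z'$-component of $X_0$ vanishes nowhere. We put $\cD=\cD^*=(-\Delta_v)^{\beta/2}$. To define $\cD f$ we require $(1+|v|)^{-m-\beta}f$ to be integrable on $K'\times\R^m$ for every compact $K'\subset\Omega'$. For $w\in\R^m$ we write $z+w=(z',v+w)$.

We give $X_0$ the degree $2$ and $X_1,\dots,X_m$ the degree $1/\beta$. Degrees add under commutators. Let $Q(z)\ge2$ be the least total degree of $N$ commutators, the $X_i$ included, which form a basis at $z$. For \eqref{eq:kolmo},
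\[
Q=2+\sum_{i=0}^\kappa(2i+1/\beta)\,d_i ,
\]
which equals $4d+2$ for the local kinetic equation in dimension $d$.

Section~\ref{sec:scales} recalls the control distance $d$ attached to these degrees. Its balls are denoted by $B(z,r)$. Euclidean balls are denoted by $\BB(x,r)$, and $\BB_r=\BB(0,r)$.

\subsection{Main results}

\begin{definition}
For $\su\in\R^m$ let $X^\su=X_0+\sum_i\su_iX_i$. A \emph{trajectory} is a finite concatenation of integral curves of such fields, each run forward for a positive time. We write $x\prec y$ if a trajectory in $\Omega$ leads from $x$ to $y$. We write $U^-\prec U^+$ if this holds for all $x\in U^-$ and $y\in U^+$.
\end{definition}

We consider $f\in L^1_{\rm loc}$ such that, in the sense of distributions,
\begin{equation}\label{eq:sub}
X_0f\le\cD^*F+S,\qquad\text{with }\ \cD f,\ F,\ S\in L^p .
\end{equation}
Sub-solutions of \eqref{eq:main} correspond to $F=-A\cD f$ and $S=0$.

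\begin{theorem}[Poincar\'e inequality]\label{thm:poincare}
Assume {\bf(H)}. Let $K\subset\Omega$ be compact, $Q=\max_KQ(z)$, and
\[
1\le p\le q<\infty,\qquad\frac1p-\frac1q\le\frac1Q .
\]

{\rm(a)} Let $U^-\prec U^+$ be open, and let $K^\pm\subset U^\pm\cap K$ be compact sets of positive measure. There is $C$ such that, for every $f$ satisfying \eqref{eq:sub} in $\Omega$, there is $c\in\R$ with
\begin{equation}\label{eq:poincare}
\|(f-c)_+\|_{L^q(K^+)}+\|(c-f)_+\|_{L^q(K^-)}\le C\,\big\||\cD f|+|F|+|S|\big\|_{L^p(\Omega)} .
\end{equation}
In particular $\|(f-\fint_{K^-}f)_+\|_{L^q(K^+)}$ obeys the same bound.

{\rm(b)} In the local case there are $\theta,r_0,C>0$ with the following property. Every ball $B=B(z_0,r)$ with $z_0\in K$ and $r\le r_0$ contains balls $B^+=B(z_0,\theta r)$ and $B^-=B(\bar z,\theta r)$ such that, for every $f$ satisfying \eqref{eq:sub} in $B$, there is $c\in\R$ with
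\[
\|(f-c)_+\|_{L^q(B^+)}+\|(c-f)_+\|_{L^q(B^-)}\le Cr|B|^{\frac1q-\frac1p}\big\||Xf|+|F|+r|S|\big\|_{L^p(B)} .
\]
\end{theorem}

\begin{theorem}[Optimality]\label{thm:sharp}
Assume {\bf(H)}.

{\rm(a)} If $U^\pm$ are open and $U^-\prec U^+$ fails, there is $f:\Omega\to\{0,1\}$ with $\cD f=0$ and $X_0f\le0$ which equals $0$ on a ball in $U^-$ and $1$ on a ball in $U^+$.

{\rm(b)} If \eqref{eq:poincare} holds for some $1\le p\le q<\infty$ and all $f,F,S$ as in \eqref{eq:sub}, then $1/p-1/q\le1/Q(z)$ at every interior point $z$ of $K^+$ or of $K^-$.
\end{theorem}

\begin{remarks}\label{rem:main}
\begin{enumerate}
\item Suppose that there is a time variable, with $X_0t=1$ and $Xt=0$. The proof compares $f(z_+)$ with $f(z_-)$ using only times between $t(z_-)$ and $t(z_+)$. Hence Theorem~\ref{thm:poincare}(a) remains true if $\Omega$ and $K^\pm$ are intersected with a slab $\{t_1<t<t_2\}$. For \eqref{eq:kolmo}, Kalman's criterion shows that each point precedes all later ones in the whole space. By Lemma~\ref{lem:krener} and compactness, a bounded domain suffices for two cylinders separated in time. So, for the operators \eqref{eq:kolmo} and in the geometry of \cite{ADGLMR},
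\[
\Big\|\Big(f-\fint_{Q^-}f\Big)_+\Big\|_{L^{Q/(Q-1)}(Q^+)}\lesssim\int_\Omega|\cD f| .
\]
\item Non-homogeneous drifts and $L^p$ versions are proposed in \cite[Remarks~4(3),(4)]{ADGLMR}; both are covered. The Bogovski\u{\i}-type question left open in \cite[Remarks~4(6)]{ADGLMR} is answered by Corollary~\ref{cor:bog}.
\item The exponent is optimal in the class \eqref{eq:sub}. We make no such claim for sub-solutions of \eqref{eq:main} with a fixed ellipticity ratio.
\item Unlike those of \cite{ADGLMR}, our constants are not explicit. They come from a compactness argument, which involves the vector fields only.
\end{enumerate}
\end{remarks}

In the local case, let $A$ be a measurable matrix, not necessarily symmetric, with $|A|\le\Lambda$ and $A\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2$. Put $\cL f=X_0f+X^*(AXf)$. In the next theorem and in Section~\ref{sec:harnack}, a \emph{sub-solution} is a function with $f,Xf\in L^2_{\rm loc}$ and $\cL f\le0$ in the sense of distributions. Super-solutions and solutions are defined likewise. Suprema and infima of such functions are essential ones.

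\begin{theorem}[Harnack inequalities]\label{thm:harnack}
In the local case, let $K^\pm$ and $Q$ be as in Theorem~\ref{thm:poincare}{\rm(a)}, and let $0<s<Q/(Q-2)$. Every super-solution $u\ge0$ in $\Omega$ satisfies
\[
\Big(\fint_{K^-}u^s\Big)^{1/s}\le C\inf_{K^+}u ,
\]
and every solution $u\ge0$ satisfies $\sup_{K^-}u\le C\inf_{K^+}u$. The constant depends on $A$ only through $\Lambda$.

The same holds, uniformly in $z_0$ and $r$, if $\Omega$ is replaced by a ball $B$ of Theorem~\ref{thm:poincare}{\rm(b)} and $K^\pm$ by the balls concentric with $B^\pm$ of half the radius. In particular, all solutions are locally H\"older continuous.
\end{theorem}

Harnack inequalities on reachable sets go back to Bony \cite{Bony} for smooth operators, and are in \cite{AEP} for the rough kinetic equation. The function $1-f$ from Theorem~\ref{thm:sharp}(a) shows that $U^-\prec U^+$ is also necessary for the weak Harnack inequality.

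\begin{remark}
The restriction to the local case in Theorem~\ref{thm:harnack} is needed. Consider \eqref{eq:kolmo} with $\beta<1$. Take $u=u(v)\in C_c^\infty(\BB_1)$ with $0\le u\le1$ and $u=|v|^2$ near $0$. Let $A=1+Mb(v)$, where $0\le b\in C_c^\infty(\{2<|v|<3\})$ and $b\not\equiv0$. Then $\cD u<0$ on $\supp b$, so $\cD(b\,\cD u)\ge c>0$ on $\BB_1$. For large $M$, the function $u$ is therefore a super-solution of \eqref{eq:main} in $\{|v|<1\}$. Yet its infimum is zero on every cylinder centred at $v=0$. Thus the non-local weak Harnack inequality cannot hold for large ellipticity ratios in the form stated in \cite[Theorem~5(ii)]{ADGLMR}. This does not affect \eqref{eq:old}.
\end{remark}

\subsection{Strategy of proof}

As in \cite{GM,NZ,ADGLMR,DMNZ}, we integrate along trajectories and average over their endpoints, so that $\cD^*$ can be moved onto the averaging density. Those works use explicit curves, adapted to the linear drift. We use infinitely many pieces instead, one for each scale $\theta^kr$. Each piece moves a smooth bump onto a smaller one, closer to the point under consideration. The scaling maps of Nagel, Stein and Wainger \cite{NSW} reduce all the pieces to a compact family of problems at unit scale. The outcome is a one-sided bound of $f$ by a Riesz potential, in the spirit of \cite{FLW}. This settles $p>1$.

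For $p=1$ the Riesz potential is only of weak type, and the usual truncation argument is unavailable because truncation does not preserve \eqref{eq:sub}. We use the freedom in the trajectories: at each scale they can avoid one prescribed point. We make them avoid the point where $|\cD f|+|F|+|S|$ concentrates, and show that the rest of the potential is of strong type. The principle that concentration at a point is the only obstruction at $p=1$ comes from the theory of Bourgain--Brezis inequalities \cite{BB}, and the idea of exploiting it scale by scale is Stolyarov's \cite{St1}; see \cite{St2} for anisotropic Euclidean results. The summation over scales follows the proof of Wolff's inequality \cite{HW}.

For the Harnack inequality we follow Moser \cite{Moser} and estimate $\log u$. Absorbing the first-order terms into the quadratic one along trajectories is an idea of \cite{NZ2,DMNZ}. With our chains it gives exponential integrability directly.

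\subsection{Outline}
Section~\ref{sec:traj} builds the trajectories. Theorems~\ref{thm:poincare} and~\ref{thm:sharp} are proved in Section~\ref{sec:proof}, and Theorem~\ref{thm:harnack} in Section~\ref{sec:harnack}.

\section{Construction of the trajectories}\label{sec:traj}

\subsection{The base case: a single scale}

Let $Y=(Y_0,\dots,Y_m)$ be smooth vector fields on an open set $O\subset\R^N$. The trajectory from $x$ with controls $\su^1,\dots,\su^n$ and durations $\tau\in(0,\infty)^n$ ends at
\[
E_\tau(x)=e^{\tau_nY^{\su^n}}\circ\dots\circ e^{\tau_1Y^{\su^1}}(x).
\]
We write $x\ll y$ if $y=E_\tau(x)$ for a trajectory in $O$ such that $\partial_\tau E_\tau(x)$ has rank $N$. This is Sussmann's normal reachability \cite{Su}. The relation is open in $O\times O$, by the implicit function theorem. It is preserved by composition with $\prec$ on either side. Replacing $Y_0$ by $-Y_0$ reverses both relations. The next lemma is due to Krener \cite{Kr}.

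\begin{lemma}\label{lem:krener}
Under H\"ormander's condition, each neighbourhood of $x$ contains points $y'\ll x\ll y$, joined to $x$ inside that neighbourhood. Consequently, if $U^-\prec U^+$ are open, then $x\ll y$ for all $x\in U^-$, $y\in U^+$.
\end{lemma}

\begin{proof}
Among the trajectories from $x$ in the neighbourhood, take one for which the rank $k$ of $\partial_\tau E_\tau(x)$ is maximal. The endpoints for nearby durations form a $k$-dimensional submanifold. Every $Y^\su$ is tangent to it, since otherwise appending a short arc of $Y^\su$ would raise the rank. So all commutators are tangent to it, and $k=N$. Reversing the drift gives $y'$. For the last claim, choose $\tilde x\in U^-$ with $x\ll\tilde x$ and use $\tilde x\prec y$.
\end{proof}

A \emph{link} from a probability density $\varphi$ to a probability density $\psi$ is a pair $h\in C_c^\infty(O)$, $V\in C_c^\infty(O;\R^m)$ with
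\[
h\ge0,\qquad Y_0^*h+\sum_{i\ge1}Y_i^*V_i=\psi-\varphi .
\]
We call $\varphi\in C_c^\infty$ \emph{$L$-regular} if $0\le\varphi\le L$ and $|\nabla\varphi|\le L\varphi^{3/4}$. The fourth power of a test function is $L$-regular for some $L$.

\begin{lemma}\label{lem:link}
Let $\bar x\ll\bar y$ for a system $\bar Y$ on $O$. There are balls $U$ and $U'$ centred at $\bar x$ and $\bar y$, a compact set $O'\subset O$ and a constant $C$ such that the following holds for all $Y$ in a $C^\infty$-neighbourhood of $\bar Y$.
\begin{enumerate}
\item[(i)] Each $(x,y)\in U\times U'$ is joined by a trajectory $\Gamma(x,y)\subset O'$, which is a $C$-Lipschitz function of $(x,y)$ for the Hausdorff distance.
\item[(ii)] For every point $a$ and $0<\eta<1$, the set of $(x,y)\in U\times U'$ with $\dist(a,\Gamma(x,y))\le\eta$ has measure at most $C\eta^{N-1}$.
\item[(iii)] For non-negative $\varphi\in C_c^\infty(U)$ and $\psi\in C_c^\infty(U')$ there are smooth $h\ge0$ and $V$, supported in the union of the $\Gamma(x,y)$ with $x\in\supp\varphi$ and $y\in\supp\psi$, such that
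\[
Y_0^*h+\sum_{i\ge1}Y_i^*V_i=\psi\int\varphi-\varphi\int\psi .
\]
If $\varphi$ and $\psi$ are $L$-regular, then
\begin{equation}\label{eq:unit}
h\le C_L,\qquad|V|\le C_Lh,\qquad|\nabla h|+|\nabla V|\le C_Lh^{3/4}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Keep the controls of a trajectory realising $\bar x\ll\bar y$. Let $N$ of the durations, chosen to give rank $N$, vary in a small ball $\mathcal T$, and freeze the others. By the inverse function theorem with parameters, for $x\in U$ and $Y$ near $\bar Y$ the map $\tau\mapsto E_\tau(x)$ is a uniformly bi-Lipschitz diffeomorphism from $\mathcal T$ onto a set containing $U'$. Solving $E_\tau(x)=y$ gives (i).

For $s\in[j-1,j]$, let $\Gamma_{\tau,s}(x)$ be the point reached after $j-1$ arcs and the fraction $s-j+1$ of the $j$-th arc, and put $j(s)=j$. The maps $\Gamma_{\tau,s}$ are compositions of flows. So they are diffeomorphisms onto their images, with uniform $C^2$ bounds for them and their inverses, and they are Lipschitz in $s$.

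For (ii), change variables from $y$ to $\tau$, fix $\tau$, and sample $s$ at $O(1/\eta)$ values with spacing $\eta$. For each value, the set $\{x:|\Gamma_{\tau,s}(x)-a|\le C\eta\}$ has measure $O(\eta^N)$.

For (iii), put $\varrho_\tau(x)=\varphi(x)\psi(E_\tau x)\,|\det\partial_\tau E_\tau(x)|$. Let $\varrho_{\tau,s}$ be the density of the image of $\varrho_\tau\dd x$ under $\Gamma_{\tau,s}$, and set
\[
h=\int_{\mathcal T}\int_0^n\tau_{j(s)}\,\varrho_{\tau,s}\dd s\dd\tau,\qquad
V=\int_{\mathcal T}\int_0^n\tau_{j(s)}\,\su^{j(s)}\varrho_{\tau,s}\dd s\dd\tau .
\]
For a test function $f$, integration along the trajectories gives
\begin{align*}
\int\Big(hY_0f+\sum_iV_iY_if\Big)&=\iint\big(f(E_\tau x)-f(x)\big)\varrho_\tau(x)\dd x\dd\tau\\
&=\iint\big(f(y)-f(x)\big)\varphi(x)\psi(y)\dd x\dd y ,
\end{align*}
which is the required identity. If $\varphi,\psi$ are $L$-regular, all the $\varrho_{\tau,s}$ are $C_L$-regular. The durations are bounded above and below, so \eqref{eq:unit} follows from H\"older's inequality.
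\end{proof}

\begin{corollary}\label{cor:bog}
Assume {\bf(H)}. Let $U^-\prec U^+$ be open and $\Sigma^\pm\subset U^\pm$ compact. Any two smooth probability densities $\varphi$ and $\psi$, supported in $\Sigma^-$ and $\Sigma^+$ respectively, are joined by a link for $X_0,\dots,X_m$. It is supported in a compact subset of $\Omega$ which depends only on $\Sigma^\pm$, and it satisfies \eqref{eq:unit} if $\varphi,\psi$ are $L$-regular.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:krener}, finitely many products $U\times U'$ from Lemma~\ref{lem:link} cover $\Sigma^-\times\Sigma^+$. Take finite partitions of unity $(\zeta^\pm_i)$ near $\Sigma^\pm$, of the form $a_i^4/\sum_la_l^4$ with $a_i\in C_c^\infty$. Choose them so fine that each $\supp\zeta_i^-\times\supp\zeta_j^+$ lies in one of the products. Apply (iii) to $\zeta_i^-\varphi$ and $\zeta_j^+\psi$, and sum over $i,j$.
\end{proof}

\subsection{The general case: all scales}\label{sec:scales}

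Fix $K$ and $Q$ as in Theorem~\ref{thm:poincare}. Then $Q(z)\le Q$ in a neighbourhood of $K$. Let $D=\max(Q,1/\beta)$, and list as $Z_j$ the commutators of degree $d_j\le D$, the $X_i$ included. They span $\R^N$ near $K$, and there $[Z_j,Z_k]$ is a smooth combination of the $Z_l$ with $d_l\le d_j+d_k$.

Let $d(z,y)$ be the infimum of the $r$ for which $z$ and $y$ are joined by an absolutely continuous path $\gamma:[0,1]\to\Omega$ with $\gamma'=\sum_ja_jr^{d_j}Z_j(\gamma)$ and $\sum_j a_j^2\le1$. Since $d_j\ge1$, this is a metric, possibly with infinite values. From now on, centres of balls lie in a small neighbourhood of $K$, radii are small, and constants do not depend on either.

We use the following theorem of Nagel, Stein and Wainger \cite{NSW}, in the form given by Stovall and Street \cite[Section~7.1]{SS}, which allows real degrees $d_j\ge1$.

\begin{theorem}[\cite{NSW,SS}]\label{thm:nsw}
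One has
\[
|B(z,r)|\simeq\sum_{j_1,\dots,j_N}|\det(Z_{j_1},\dots,Z_{j_N})(z)|\,r^{d_{j_1}+\dots+d_{j_N}} .
\]
There is a diffeomorphism $\Phi=\Phi_{z,r}$ from $\BB_1$ onto an open subset of $B(z,r)$, with $\Phi(0)=z$ and Jacobian $J\simeq|B(z,r)|$. The fields $\tilde Z_j=\Phi^*(r^{d_j}Z_j)$ are bounded in every $C^k(\BB_1)$, and the largest determinant of $N$ of them is bounded below on $\BB_1$. All bounds are uniform in $z$ and $r$.
\end{theorem}

We record three consequences. First, the measure is locally doubling. So the Lebesgue differentiation theorem and the maximal inequalities hold for these balls. In the sum above, the terms of total degree at most $Q$ dominate the others, and hence
\begin{equation}\label{eq:vol}
|B(z,sr)|\gtrsim s^Q|B(z,r)|\qquad(0<s\le1).
\end{equation}

Second, for $x\in\BB_{3/4}$ and small $s$,
\begin{equation}\label{eq:balls}
\Phi\big(\BB(x,cs^D)\big)\subset B(\Phi(x),sr)\subset\Phi\big(\BB(x,Cs)\big).
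\end{equation}
For the first inclusion, express the velocity of a segment in terms of the $\tilde Z_j$. For the second, note that paths admissible for the radius $sr$ have speed $O(s)$ in the chart.

Third, $\tilde Z_j\log J=r^{d_j}(\dv Z_j)\circ\Phi-\dv\tilde Z_j$, so that $|\nabla\log J|\lesssim1$. For fixed $\theta$, a change of charts $\Phi_{z,r}^{-1}\circ\Phi_{y,\theta r}$ sends the fields $\tilde Z_j$ of one chart to $\theta^{d_j}$ times those of the other. So its differential, the inverse of its differential and the logarithmic gradient of its Jacobian are bounded. It therefore maps $L$-regular densities to $C_L$-regular ones. The same holds for $\Phi_{z,r}$ itself when $r$ is fixed.

Let $Y^{z,r}$ be the system $\Phi^*(r^2X_0),\Phi^*(r^{1/\beta}X_1),\dots,\Phi^*(r^{1/\beta}X_m)$. We say that a link $(h,V)$ for $X_0,\dots,X_m$ has \emph{size $(r,B)$} if it is supported in $B$ and if $\hat h=r^{-2}|B|h$ and $\hat V=r^{-1/\beta}|B|V$ satisfy
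\begin{equation}\label{eq:size}
\hat h\lesssim1,\qquad|\hat V|\lesssim\hat h,\qquad r^{1/\beta}\big(|X\hat h|+|X\hat V|\big)\lesssim\hat h^{3/4}.
\end{equation}
If $(\tilde h,\tilde V)$ is a link for $Y^{z,r}$ satisfying \eqref{eq:unit}, then $(r^2\tilde h/J,\ r^{1/\beta}\tilde V/J)\circ\Phi^{-1}$ is a link of size $(r,B(z,r))$ between the image densities.

\begin{lemma}\label{lem:fibre}
In the non-local case, $d(y,y+w)\le|w|^\beta$. Moreover, for $y$ near $K$ and small $R$:
\begin{enumerate}
\item[(i)] if $d(y,y+w)<R$, then $|w|^\beta\lesssim R$;
\item[(ii)] if $|w|^\beta\le R$ and $d(y,\tilde y)<sR$ with $s\le1$, then $d(y+w,\tilde y+w)\lesssim s^{1/D}R$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first bound follows by using a segment.

(i) Every non-zero $Z_j$ other than $X_0$ has degree at least $1/\beta$. An admissible path thus satisfies $\gamma'=b(s)X_0(\gamma)+O(R^{1/\beta})$ with $|b|\le R^2$. By Gr\"onwall's lemma, $y+w=e^{aX_0}y+O(R^{1/\beta})$, where $a=\int_0^1b$. The $z'$-component of $X_0$ does not vanish and $a$ is small, so the $z'$-component of this identity gives $|a|\lesssim R^{1/\beta}$. Hence $|w|\lesssim R^{1/\beta}$.

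(ii) By the triangle inequality we may take $s$ small. In the chart $\Phi_{y,CR}$ with $C$ large, translation by $w$ is the time-one flow of a field with small $C^1$ norm. It therefore maps $\BB_{1/4}$ into $\BB_{1/2}$ with Lipschitz constant at most $2$. Now use both inclusions in \eqref{eq:balls}.
\end{proof}

The next proposition is the main construction. Given $r$ and $\theta$, we write
\[
r_k=\theta^kr,\qquad\lambda_k(z,y)=1+d(z,y)/r_k\qquad(k\ge1).
\]

\begin{proposition}\label{prop:chain}
There are $\theta,\var,r_*\in(0,1/2)$ and $L$ with the following property. Let $z$ be near $K$, let $r\le r_*$, and let $y_k\in B(z,r_*)$, $k\ge1$, be arbitrary points. Then there are probability densities $\varphi_k$, each the image under $\Phi_{z,r_k}$ of an $L$-regular density, and links $(h_k,V_k)$ from $\varphi_k$ to $\varphi_{k+1}$ of size $(r_k,B(z,r_k))$, which vanish on
\[
N_k=B\big(y_k,\ \var r_k\lambda_k(z,y_k)^{-D}\big).
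\]
In the non-local case they vanish on $N_k+\R^m$. The constants do not depend on the $y_k$. The same holds with $-X_0$ in place of $X_0$.
\end{proposition}

\begin{proof}
\emph{Step 1: uniformity.} By Theorem~\ref{thm:nsw}, the systems $Y^{z,r}$, with either sign of the drift, have compact closure in $C^\infty(\BB_1)$. Every system in the closure satisfies H\"ormander's condition. For each of them, Lemma~\ref{lem:krener} gives a point $\bar x\ll0$ in $O=\BB_{1/2}$, and Lemma~\ref{lem:link} applies to all nearby systems.

Take a finite subcover. We obtain $\rho>0$ such that, for all $z$ and $r$, Lemma~\ref{lem:link} holds for $Y^{z,r}$ with uniform constants and with
\[
U=\BB(\bar x_{z,r},2\rho),\qquad U'=\BB_{2\rho},\qquad O'\subset\BB_{1/2}.
\]
By \eqref{eq:balls} we can fix $\theta$ so that
\begin{equation}\label{eq:theta}
B(\Phi_{z,r}(x),2\theta r)\subset\Phi_{z,r}(\BB(x,\rho))\qquad\text{for }x=0\text{ and }x=\bar x_{z,r}.
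\end{equation}
Put $\Phi_k=\Phi_{z,r_k}$, $P_k=\BB(\bar x_{z,r_k},\rho)$ and $\Theta_k=\Phi_k^{-1}\circ\Phi_{k+1}:\BB_1\to\BB_\rho$. Let $\Gamma_k$ denote the trajectories of Lemma~\ref{lem:link} for $Y^{z,r_k}$.

\emph{Step 2: avoiding the obstacles.} Let $\mathcal O_k$ be the set of $x\in\BB_{3/4}$ such that $\Phi_k(x)=y_k$ in the local case, or $\Phi_k(x)\in y_k+\R^m$ in the non-local case. We claim that $\mathcal O_k$ is covered by $C\eta^{2-N}$ balls of radius $\eta$, for small $\eta$. This is clear in the local case. In the non-local case, Lemma~\ref{lem:fibre}(i) shows that $\Phi_k(\mathcal O_k)$ lies in an $m$-dimensional cube of side $Cr_k^{1/\beta}$. Divide it into $O(\eta^{-m})$ cubes of side $c\eta r_k^{1/\beta}$. The fields $Y_i^{z,r_k}$ are bounded, so the part of $\mathcal O_k$ coming from one cube has diameter less than $\eta$. As $m\le N-2$, the claim follows.

Give each $P_k$ the uniform probability. Call $(x,x')\in P_k\times P_{k+1}$ \emph{good} if $\Gamma_k(x,\Theta_kx')$ stays at distance more than $2\eta$ from $\mathcal O_k$. By Lemma~\ref{lem:link}(ii), the other pairs have probability at most $C\eta$. Fix $\eta$ so that this is less than $1/4$. Let $\mathcal G_k$ be the set of $x\in P_k$ for which more than half of the $x'$ give a good pair. By Markov's inequality, $\mathcal G_k$ has probability more than $1/2$. So we can choose successively $x_k\in\mathcal G_k$ such that every pair $(x_k,x_{k+1})$ is good.

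Fix an $L$-regular probability density $\phi$ supported in $\BB_{c\eta}$, with $c$ small. Let $\varphi_k$ be the image of $\phi(\cdot-x_k)$ under $\Phi_k$. Apply Lemma~\ref{lem:link}(iii) to $\phi(\cdot-x_k)$ and the image of $\phi(\cdot-x_{k+1})$ under $\Theta_k$. This gives a link of the required size. By Lemma~\ref{lem:link}(i), its support in the chart lies in $\BB_{1/2}$, at distance at least $\eta$ from $\mathcal O_k$.

\emph{Step 3: the choice of $\var$.} By \eqref{eq:balls} there is $c_1>0$ such that $\supp h_k$ has $d$-distance at least $c_1r_k$ from $y_k$, and in the non-local case from $y_k+\R^m$. In the local case it suffices to take $\var<c_1$.

In the non-local case, suppose that $y\in N_k$ and $y+w\in\supp h_k$. Put $\lambda=\lambda_k(z,y_k)$. Then $d(y,y+w)<2\lambda r_k\le4r_*$, so $|w|^\beta\le C\lambda r_k$ if $r_*$ is small. Lemma~\ref{lem:fibre}(ii), with $R=C\lambda r_k$ and $s=\var\lambda^{-D}$, gives $d(y+w,y_k+w)\lesssim\var^{1/D}r_k$. This is impossible for small $\var$.
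\end{proof}

We now join two such chains. To treat both parts of Theorem~\ref{thm:poincare} together, we define a \emph{configuration} $(E^-,E^+,B,r)$, with $r\le r_*$, as follows.
\begin{enumerate}
\item[(a)] Let $E^\pm=K^\pm$. Fix $r$ so small that the closed $r$-neighbourhoods $\Sigma^\pm$ of $K^\pm$ are compact subsets of $U^\pm$. Let $B\subset\Omega$ be a compact set containing $\Sigma^\pm$ and the set given by Corollary~\ref{cor:bog}.
\item[(b)] Let $B=B(z_0,r)$, $E^+=B(z_0,\theta r)$ and $E^-=B(\bar z,\theta r)$, where $\bar z=\Phi_{z_0,r}(\bar x_{z_0,r})$.
\end{enumerate}
In both cases, for $z\in E:=E^-\cup E^+$ and $k\ge1$, \eqref{eq:vol} and \eqref{eq:theta} give
\begin{equation}\label{eq:vol2}
B(z,r_k)\subset B,\qquad|B(z,r_k)|\gtrsim\theta^{kQ}|B| .
\end{equation}

Given $z_\pm\in E^\pm$, apply Proposition~\ref{prop:chain} at $z_\pm$ with the drift $\pm X_0$. If $(h,V)$ is a link for $-X_0$, then $(h,-V)$ is a link for $X_0$ in the opposite direction. We obtain a sequence of links for $X_0$,
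\begin{equation}\label{eq:chain}
\cdots\longrightarrow\varphi_2^-\longrightarrow\varphi_1^-\longrightarrow\varphi_1^+\longrightarrow\varphi_2^+\longrightarrow\cdots
\end{equation}
The middle link has size $(r,B)$. In case (a) it comes from Corollary~\ref{cor:bog}. In case (b) it comes from Lemma~\ref{lem:link} in the chart $\Phi_{z_0,r}$, which applies by \eqref{eq:theta}. Since $\varphi_k^\pm\lesssim\one_{B(z_\pm,r_k)}/|B(z_\pm,r_k)|$, at Lebesgue points $z_\pm$ of any $f\in L^1_{\rm loc}$ we have
\begin{equation}\label{eq:telescope}
f(z_+)-f(z_-)=\sum_{\varphi\to\psi\text{ in }\eqref{eq:chain}}\ \int f\,(\psi-\varphi).
\end{equation}
As $0\in U'$ in Step~1, every point $y$ in the support of one of these links satisfies $z_-\prec y\prec z_+$. This justifies Remarks~\ref{rem:main}(1).

\section{Proof of the Poincar\'e inequality}\label{sec:proof}

\subsection{The pointwise estimate}

Fix a configuration, let $f$ satisfy \eqref{eq:sub}, and put $g=|\cD f|+|F|+r|S|$. Let $(h,V)$ be a link from $\varphi$ to $\psi$ of size $(\rho,B')$, with $\rho\le r$. Testing \eqref{eq:sub} with $h\ge0$ gives
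\begin{equation}\label{eq:test}
\int f(\psi-\varphi)\le\int\big(F\cdot\cD h+Sh+W\cdot\cD f\big),
\end{equation}
where $W=V$ in the local case, and $W=-(-\Delta_v)^{-\beta/2}\dv_vV$ in the non-local case.

In the latter case we have used $\int f\,\cD W=\int W\cD f$. To justify this, note that $|\partial_v^\alpha W|\lesssim(1+|v|)^{\beta-1-m-|\alpha|}$. If $\zeta_R$ is a cut-off in $v$ at scale $R$, rescaling gives $|\cD((1-\zeta_R)W)|\lesssim R^{\beta-1}(1+|v|)^{-m-\beta}$. So the identity for the test function $\zeta_RW$ passes to the limit.

In the local case put $\sigma=1$ and $\pi=\delta_0$. In the non-local case put $\sigma=\min(\beta,1-\beta)$, and let $\pi$ be the finite measure
\[
\pi=\delta_0+\min\big(|w|^{\sigma-m},|w|^{-\sigma-m}\big)\dd w\qquad\text{on }\R^m .
\]
We claim that
\begin{equation}\label{eq:kernel}
\rho^{-1}h(y)+|\cD h(y)|+|W(y)|\lesssim\frac{\rho}{|B'|}\int\one_{B'}(y+\rho^{1/\beta}w)\,\pi(\mathrm dw).
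\end{equation}
In the local case this is contained in \eqref{eq:size}. In the non-local case, the kernels of the two operators give
\begin{equation}\label{eq:diff}
|\cD h(y)|\lesssim\int\frac{|h(y+w)-h(y)|}{|w|^{m+\beta}}\dd w,\qquad
|W(y)|\lesssim\int\frac{|V(y+w)-V(y)|}{|w|^{m+1-\beta}}\dd w .
\end{equation}
By \eqref{eq:size}, the increments of $\hat h$ and $\hat V$ between $y$ and $y+\rho^{1/\beta}w$ are at most
\[
C\min(|w|,1)\big(\one_{B'}(y)+\one_{B'}(y+\rho^{1/\beta}w)\big),
\]
and \eqref{eq:kernel} follows. For the $k$-th link of Proposition~\ref{prop:chain}, the left side of \eqref{eq:kernel} vanishes on $N_k$. In the non-local case this is because the operators act only in $v$.

Until the end of Section~\ref{sec:endpoint}, \emph{integrals and norms are taken with respect to the Lebesgue measure divided by $|B|$}. For $z\in E$ define
\begin{align*}
G_k(z,y)&=\frac{|B|}{|B(z,r_k)|}\int\one_{B(z,r_k)}(y+r_k^{1/\beta}w)\,\pi(\mathrm dw),\\
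I(z)&=\sum_{k\ge1}\theta^k\int_{y\notin N_k}G_k(z,y)g(y)\dd y .
\end{align*}
The points $y_k$ defining $N_k$ are still free, and may depend on $z$ and $g$. From \eqref{eq:telescope}, \eqref{eq:test} and \eqref{eq:kernel}, with H\"older's inequality for the middle link, we get
\begin{equation}\label{eq:twopoint}
f(z_+)-f(z_-)\le Cr\big(\|g\|_p+I(z_+)+I(z_-)\big)
\end{equation}
at all Lebesgue points $z_\pm\in E^\pm$.

It is enough to find a function $T$ such that
\begin{equation}\label{eq:goal}
\|T\|_{L^q(E)}\lesssim\|g\|_p,\quad\text{and for each $z\in E$ some choice of $(y_k)$ gives }I(z)\le T(z).
\end{equation}
Indeed, let $c$ be the supremum of $f-CrT$ over the Lebesgue points of $f$ in $E^+$. By \eqref{eq:twopoint} it is finite. Almost everywhere we then have $f-c\le CrT$ on $E^+$ and $c-f\le Cr(T+\|g\|_p)$ on $E^-$. Both parts of Theorem~\ref{thm:poincare} follow.

\subsection{The case $p>1$}

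Take $y_k=z$. Let $\tilde g=g$ in the local case. In the non-local case let $\tilde g=g+\mathcal M_vg$, where $\mathcal M_v$ is the maximal operator in $v$. Then $\|\tilde g\|_p\lesssim\|g\|_p$. Since $\pi-\delta_0$ has an integrable radially decreasing density,
\[
I(z)\le T(z):=C\sum_k\theta^k\fint_{B(z,r_k)}\tilde g .
\]
Let $\mathcal M$ be the maximal operator over small balls for $d$, acting on functions extended by zero outside $B$. For $p<Q$, \eqref{eq:vol2} and Hedberg's argument \cite{He} give
\begin{equation}\label{eq:hedberg}
T\lesssim\sum_k\theta^k\min\big(\mathcal M\tilde g,\ \theta^{-kQ/p}\|\tilde g\|_{L^p(B)}\big)\lesssim(\mathcal M\tilde g)^{1-p/Q}\,\|\tilde g\|_{L^p(B)}^{p/Q}.
\end{equation}
Hence $\|T\|_{L^{pQ/(Q-p)}(E)}\lesssim\|\tilde g\|_{L^p(B)}$. The remaining pairs $(p,q)$ with $p>1$ follow by H\"older's inequality on $B$.

\subsection{The case $p=1$}\label{sec:endpoint}

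We may assume $q=Q/(Q-1)\in(1,2]$. We use only two properties of the kernels:
\begin{equation}\label{eq:G}
G_k\lesssim\theta^{-kQ},\qquad\int_{\{z\in E:\ \lambda_k(z,y)\ge t\}}G_k(z,y)\dd z\lesssim t^{-\sigma}\quad(t\ge1).
\end{equation}
The first follows from \eqref{eq:vol2}. For the second, the integral in $z$ for a fixed $w$ is bounded, by doubling. Moreover $y+r_k^{1/\beta}w\in B(z,r_k)$ implies $\lambda_k(z,y)\le2+|w|^\beta$, and $\pi\{2+|w|^\beta\ge t\}\lesssim t^{-\sigma}$.

If $d(z,y)\ge r_*$, then $\lambda_k(z,y)\ge\theta^{-k}$. By \eqref{eq:G}, this part of $\theta^kG_k(\cdot,y)$ has $L^q$ norm $O(\theta^{k\sigma/q})$. By Minkowski's inequality, its total contribution to $I$ is bounded by a function $T^{\rm far}$ with $\|T^{\rm far}\|_q\lesssim\|g\|_1$.

For the rest, let $\mu$ be the measure $g\dd y$ restricted to the $r_*$-neighbourhood of $E$, and let $\|\mu\|$ be its mass. For $j\ge0$ put
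\[
G_{k,j}=G_k\one_{\{d<r_*\}}\one_{\{2^j\le\lambda_k<2^{j+1}\}},\qquad
\gamma=\frac\sigma4,\qquad\var_j=\frac\var2\,2^{-D(j+2)},\qquad\delta_j=\frac{4^{-\gamma j}}8 .
\]
We measure the mass near $y$ at scale $r_k$ by
\[
M_k(y)=\int\lambda_k(y,x)^{-\gamma}\,\mu(\mathrm dx).
\]
It is non-increasing in $k$ and at most $\|\mu\|$. Let $L_{k,j}$ be the set of $y$ such that
\[
\int_{\{d(y,x)\ge\var_jr_k\}}\lambda_k(y,x)^{-\gamma}\,\mu(\mathrm dx)\ge\delta_jM_k(y).
\]
These are the points at which a definite part of the nearby mass is not concentrated.

\medskip\noindent\emph{Step 1: the concentration points fit in one ball.}
Fix $z$ and $k$. Call $y$ \emph{heavy} if $G_{k,j}(z,y)>0$ and $y\notin L_{k,j}$ for some $j$. In that case the ball $b=B(y,\var_jr_k)$ satisfies $\mu(b)\ge M_k(y)/2>0$.

Let $y,y'$ be heavy, with indices $j\le j'$ and balls $b,b'$. Suppose that the balls are disjoint. We have $\lambda_k(y,\cdot)\le2^{j'+2}$ on $b'$ and $\lambda_k(y',\cdot)\le2^{j'+2}$ on $b$. Therefore
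\[
2^{-\gamma(j'+2)}\mu(b')<2\delta_j\,\mu(b),\qquad2^{-\gamma(j'+2)}\mu(b)<2\delta_{j'}\,\mu(b').
\]
Multiplying gives $4^{-\gamma(j'+2)}<4\delta_j\delta_{j'}\le4^{-\gamma j'-2}$, which is false because $\gamma<1$.

So the balls meet, and $d(y,y')<2\var_jr_k\le r_k$. Thus $\lambda_k(z,y)$ and $\lambda_k(z,y')$ are both at most $2^{j+2}$, and $d(y,y')<\var r_k\lambda^{-D}$ whichever of the two $\lambda$ denotes. We choose for $y_k$ any heavy point, or $z$ if there is none. Then $N_k$ contains all heavy points, and
\[
I\le T:=T^{\rm far}+\sum_{j\ge0}T^j,\qquad T^j=\sum_{k\ge1}T^j_k,\qquad T_k^j(z)=\theta^k\int_{L_{k,j}}G_{k,j}(z,y)\,\mu(\mathrm dy).
\]
The function $T$ is measurable and does not depend on the choices made.

\medskip\noindent\emph{Step 2: the mass decreases at the remaining points.}
If $d(y,x)\ge\var_jr_k$, then $\lambda_k(y,x)/\lambda_{k+n}(y,x)\le2\theta^n/\var_j$. Choose $n=n_j\lesssim1+j$ with $(2\theta^n/\var_j)^\gamma\le1/2$. Then
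\[
M_{k+n}(y)\le(1-\delta_j/2)\,M_k(y)\qquad\text{for }y\in L_{k,j}.
\]
Summing a geometric series in each residue class of $k$ modulo $n$, we get for every $y$
\begin{equation}\label{eq:decay}
\sum_{k:\ y\in L_{k,j}}M_k(y)^{q-1}\lesssim(1+j)\,4^{\gamma j}\,\|\mu\|^{q-1}.
\end{equation}

\medskip\noindent\emph{Step 3: summation over the scales.}
Fix $j$ and put $R_k=\sum_{l\ge k}T^j_l$. Then $(T^j)^q\le q\sum_kT_k^jR_k^{q-1}$. If $l\ge k$ and $G_{k,j}(z,y)G_{l,j}(z,x)>0$, then $x\in B(y,2^{j+2}r_k)$. Using the first bound of \eqref{eq:G} for $G_{k,j}$ and the second for $G_{l,j}$, we find
\begin{align*}
\int_EG_{k,j}(z,y)R_k(z)\dd z&\lesssim\theta^{-kQ}\sum_{l\ge k}\theta^l\,2^{-\sigma j}\mu\big(B(y,2^{j+2}r_k)\big)\\
&\lesssim\theta^{k(1-Q)}\,2^{(\gamma-\sigma)j}M_k(y).
\end{align*}
Now $0<q-1\le1$ and $(Q-1)(q-1)=1$. H\"older's inequality and \eqref{eq:G} give
\begin{align*}
\theta^k\int_EG_{k,j}(z,y)R_k(z)^{q-1}\dd z&\le\theta^k\Big(\int_EG_{k,j}\dd z\Big)^{2-q}\Big(\int_EG_{k,j}R_k\dd z\Big)^{q-1}\\
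&\lesssim2^{(\gamma-\sigma)j}M_k(y)^{q-1}.
\end{align*}
Integrate over $y\in L_{k,j}$ with respect to $\mu$, sum over $k$, and use \eqref{eq:decay}. As $\sigma=4\gamma$, this yields
\[
\int_E(T^j)^q\lesssim(1+j)\,2^{-\gamma j}\,\|\mu\|^q .
\]
Summing the $L^q$ norms over $j$ proves \eqref{eq:goal}, and with it Theorem~\ref{thm:poincare}.\qed

\subsection{Proof of Theorem~\ref{thm:sharp}}

(a) Take $x\in U^-$ and $y\in U^+$ with $x\not\prec y$. The set $\mathcal R=\{z:x\ll z\}$ is open and invariant under the forward flow of every $X^\su$. Hence $X^\su\one_{\mathcal R}\ge0$ in the sense of distributions for all $\su\in\R^m$. This forces $X\one_{\mathcal R}=0$ and $X_0\one_{\mathcal R}\ge0$. In the non-local case $\one_{\mathcal R}$ is then independent of $v$, so $\cD\one_{\mathcal R}=0$ as well. By Lemma~\ref{lem:krener}, the open sets $\mathcal R\cap U^-$ and $\{z\in U^+:z\ll y\}$ are non-empty. The second is disjoint from $\mathcal R$. Take $f=1-\one_{\mathcal R}$.

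(b) We may assume $q>1$. By the symmetry $(f,X_0)\mapsto(-f,-X_0)$ we may assume that $z$ is interior to $K^+$. Along a sequence $r\to0$, the systems $Y=Y^{z,r}$ converge to a H\"ormander system. Since $N\ge2$, its fields of index $i\ge1$ cannot all vanish identically on $\BB_{1/2}$. So there are $i\ge1$, a coordinate $x_l$ and a ball $O\subset\BB_{1/2}$ such that $|Y_ix_l|\gtrsim1$ on $O$, for small $r$ in the sequence.

Fix $0\le\zeta\in C_c^\infty(O)$ with $\zeta\not\equiv0$, and $\delta>0$. Put $\nu=r^{-\delta}$, $\tilde f=\zeta\cos(\nu x_l)$ and $f=\tilde f\circ\Phi_{z,r}^{-1}$. For $b\in C_c^\infty(O)$,
\[
be^{\mathrm i\nu x_l}=Y_i\Big(\frac{b\,e^{\mathrm i\nu x_l}}{\mathrm i\nu Y_ix_l}\Big)-e^{\mathrm i\nu x_l}\,Y_i\Big(\frac b{\mathrm i\nu Y_ix_l}\Big).
\]
Using this finitely many times, we write $Y_0\tilde f=Y_i\tilde W+\tilde S$ with $\tilde W,\tilde S\in C_c^\infty(O)$ and $|\tilde W|\lesssim1$, $|\nabla\tilde W|\lesssim\nu$, $|\tilde S|\lesssim r$. Thus
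\[
X_0f=X_iW+S,\qquad W=r^{1/\beta-2}\,\tilde W\circ\Phi_{z,r}^{-1},\qquad|S|\lesssim r^{-1}.
\]
In the local case take $F_i=-W$, and move $-W\dv X_i$ into $S$. In the non-local case take $F=(-\Delta_v)^{-\beta/2}\partial_{v_i}W$. The kernel bounds \eqref{eq:diff} and Minkowski's inequality give
\[
\|F\|_p\lesssim\|W\|_p^\beta\|\nabla_vW\|_p^{1-\beta},\qquad\|\cD f\|_p\lesssim\|f\|_p^{1-\beta}\|\nabla_vf\|_p^\beta .
\]
In both cases the right side of \eqref{eq:poincare} is $O(\nu r^{-1}|B(z,r)|^{1/p})$. On the other hand, $\|f_+\|_q\gtrsim|B(z,r)|^{1/q}$ and $|\fint_{K^-}f|\lesssim|B(z,r)|$. For fixed $z$ we have $|B(z,r)|\simeq r^{Q(z)}$. Letting $r\to0$ gives $Q(z)(1/p-1/q)\le1+\delta$, and $\delta$ is arbitrary.\qed

\section{Proof of the Harnack inequalities}\label{sec:harnack}

In this section $\beta=1$, and constants may depend on $\Lambda$.

\begin{lemma}\label{lem:renorm}
Let $f$ be a sub-solution with values in a closed interval. Let $H$ be convex, non-decreasing and $C^2$ on that interval, with $H'$ and $H''$ bounded. Then
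\[
\cL H(f)\le-\Lambda^{-1}H''(f)|Xf|^2 .
\]
\end{lemma}

\begin{proof}
Put $F=-AXf$, and let $f_n,F_n$ be Euclidean mollifications. By Friedrichs' lemma, the commutator of the mollifier with a smooth first-order operator tends to zero strongly on $L^2_{\rm loc}$. Hence $Xf_n\to Xf$ in $L^2_{\rm loc}$, and $X_0f_n\le X^*F_n+S_n$ with $S_n\to0$ in $L^2_{\rm loc}$. Multiplying by $H'(f_n)$ gives
\[
X_0H(f_n)\le X^*\big(H'(f_n)F_n\big)+H''(f_n)F_n\cdot Xf_n+H'(f_n)S_n .
\]
Pass to the limit along a subsequence converging almost everywhere.
\end{proof}

By approximation, $(f-l)_+$ is a sub-solution for every $l\in\R$. If $u\ge\delta>0$ is a super-solution, the lemma applies to $f=-u$. It shows that $-\log u$, $u^{-b}$ for $b>0$, and $-u^b$ for $0<b<1$ are sub-solutions.

\begin{lemma}\label{lem:cross}
In either configuration there is $\alpha\in(0,1)$ such that every super-solution $u\ge\delta>0$ satisfies
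\[
\int_{E^-}u^\alpha\int_{E^+}u^{-\alpha}\lesssim|B|^2 .
\]
The constants do not depend on $\delta$, nor on $z_0$ and $r$ in configuration {\rm(b)}.
\end{lemma}

\begin{proof}
The function $\ell=-\log u$ satisfies $\cL\ell\le-\Lambda^{-1}|X\ell|^2$. Consider a link of size $(\rho,B')$, and put $a=\rho|X\ell|$. By \eqref{eq:size},
\begin{align*}
\int\ell\,(\psi-\varphi)&\le\int\Big[\big(\Lambda|Xh|+|V|\big)|X\ell|-\Lambda^{-1}h|X\ell|^2\Big]\\
&\le\fint_{B'}\big(Ca\hat h^{3/4}-\Lambda^{-1}a^2\hat h\big)\lesssim\fint_{B'}\omega(a),
\end{align*}
where $\omega(a)=\min(a,a^{-2})$. In the last step we used that $\hat h\lesssim1$, and that the integrand is positive only where $\hat h^{1/4}<C\Lambda/a$. So \eqref{eq:telescope} gives
\begin{equation}\label{eq:log}
\ell(z_+)-\ell(z_-)\lesssim1+T(z_+)+T(z_-),\qquad T(z)=\sum_{k\ge1}\fint_{B(z,r_k)}\omega(r_k|X\ell|).
\end{equation}

The sum $\sum_k\omega(r_ka)$ is bounded uniformly in $a\ge0$. For $E'\subset E$, Fubini's theorem and doubling therefore give
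\[
\int_{E'}T\lesssim\int_B\mathcal M\one_{E'}\le\int_0^1\min\Big(|B|,\frac{C|E'|}t\Big)\dd t\lesssim|E'|\Big(1+\log\frac{|B|}{|E'|}\Big),
\]
by the weak $(1,1)$ inequality. The choice $E'=E\cap\{T>t\}$ shows that $|E'|\lesssim e^{-ct}|B|$. Hence $\int_Ee^{cT/2}\lesssim|B|$. Now multiply \eqref{eq:log} by a small $\alpha$, exponentiate, and integrate over $E^-\times E^+$.
\end{proof}

The remaining steps are the iterations of De Giorgi and Moser. The estimates \eqref{eq:vol} and \eqref{eq:hedberg} remain true if $Q$ is increased. So we may assume $Q>2$ and $s<\chi:=Q/(Q-2)$.

\begin{lemma}\label{lem:gain}
In $B(y,R)$, let $f$ be a non-negative sub-solution, or let $f=u^{b/2}$, where $u\ge\delta>0$ is a super-solution and $0<b<1$. Then, for a fixed $c>0$ and a constant which may depend on $b$,
\begin{equation}\label{eq:gain}
\Big(\fint_{B(y,cR)}f^{2\chi}\Big)^{1/\chi}\lesssim\fint_{B(y,R)}f^2 .
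\end{equation}
In the first case, for every $\alpha\in(0,2]$,
\begin{equation}\label{eq:sup}
\sup_{B(y,R/2)}f\lesssim_\alpha\Big(\fint_{B(y,R)}f^\alpha\Big)^{1/\alpha}.
\end{equation}
\end{lemma}

\begin{proof}
A fixed cut-off in the chart $\Phi_{y,R}$ gives $\zeta\in C_c^\infty(B(y,R))$ with $\zeta=1$ on $B(y,2cR)$, $|X\zeta|\lesssim R^{-1}$ and $|X_0^*(\zeta^2)|\lesssim R^{-2}$. Test Lemma~\ref{lem:renorm} with $\zeta^2$. In the first case let $H(f)$ increase to $f^2$, and in the second take $H(-u)=-u^b$. After Young's inequality, both give
\[
\int\zeta^2|Xf|^2\lesssim R^{-2}\int_{B(y,R)}f^2 .
\]
In both cases $\pm X_0f\le X^*F$ for one of the two signs, with $|F|\le\Lambda|Xf|$. Apply Proposition~\ref{prop:chain} for that sign with $r=cR$, and use \eqref{eq:test} and \eqref{eq:kernel}. For almost every $z\in B(y,cR)$ we get
\[
f(z)\lesssim\fint_{B(z,r_1)}f+\sum_{k\ge1}r_k\fint_{B(z,r_k)}|Xf| .
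\]
Then \eqref{eq:gain} follows from \eqref{eq:hedberg} with $p=2$ and $B=B(y,2cR)$.

Write $B_t=B(y,t)$, and let $R/2\le t<t'\le R$. Cover $B_t$ by $O((R/(t'-t))^Q)$ balls of radius $c(t'-t)$ centred in $B_t$. Then \eqref{eq:gain} gives
\[
\Big(\frac1{|B_R|}\int_{B_t}f^{2\chi}\Big)^{1/\chi}\lesssim\Big(\frac R{t'-t}\Big)^C\frac1{|B_R|}\int_{B_{t'}}f^2 .
\]
For a sub-solution, put $t_n=R(1+2^{-n})/2$, $l_n=l(1-2^{-n})$ and
\[
e_n=\frac1{l^2|B_R|}\int_{B_{t_n}}(f-l_n)_+^2 .
\]
Apply the last inequality to $(f-l_{n+1})_+$. With H\"older's and Chebyshev's inequalities it gives $e_{n+1}\le C^{n+1}e_n^{2-1/\chi}$. So $e_n\to0$ when $e_0$ is small, which is \eqref{eq:sup} for $\alpha=2$. For $\alpha<2$, this bound on balls of radius $t'-t$ and Young's inequality give
\[
\sup_{B_t}f\le\frac12\sup_{B_{t'}}f+C\Big(\frac R{t'-t}\Big)^{Q/\alpha}\Big(\fint_{B_R}f^\alpha\Big)^{1/\alpha}.
\]
Iterate along radii increasing from $R/2$ to $3R/4$, with gaps in geometric progression of ratio close to $1$. This proves \eqref{eq:sup}.
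\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:harnack}]
Replace $u$ by $u+\delta$, and let $\delta\to0$ at the end. For the first statement, use configuration (a) with small compact neighbourhoods $E^\pm$ of $K^\pm$, on which we still have $Q(z)\le Q$. For the second, use configuration (b), and let $K^\pm$ denote the balls of half the radius.

Apply \eqref{eq:sup} to the sub-solution $u^{-1}$, and then Lemma~\ref{lem:cross}. This gives
\[
\Big(\fint_{E^-}u^\alpha\Big)^{1/\alpha}\lesssim\Big(\fint_{E^+}u^{-\alpha}\Big)^{-1/\alpha}\lesssim\inf_{K^+}u .
\]
Choose $n$ with $s\chi^{-n}\le\alpha$. Apply \eqref{eq:gain} with $b=s\chi^{-n},\dots,s\chi^{-1}$, all less than $1$, on finite coverings of $n$ nested neighbourhoods between $E^-$ and $K^-$. This bounds $(\fint_{K^-}u^s)^{1/s}$ by a multiple of the left side. If $u$ is a solution, \eqref{eq:sup} does the same for $\sup_{K^-}u$.

Finally, let $f$ be any solution. It is locally bounded, by \eqref{eq:sup} for its positive and negative parts. Apply the Harnack inequality in $B=B(z_0,r)$ to $\sup_Bf-f$ and to $f-\inf_Bf$, and add the results. We obtain
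\[
\operatorname*{osc}_{B(z_0,\theta r/2)}f\le(1-C^{-1})\operatorname*{osc}_{B(z_0,r)}f .
\]
So $f$ has a representative which is H\"older continuous for $d$. By \eqref{eq:balls}, it is also H\"older continuous for the Euclidean distance.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADGLMR}
{\sc Anceschi, F., Dietert, H., Guerand, J., Loher, A., Mouhot, C., and Rebucci, A.}
Poincar\'e inequality and quantitative De Giorgi method for hypoelliptic operators.
arXiv:2401.12194 (version of April 2026).

\bibitem{AEP}
{\sc Anceschi, F., Eleuteri, M., and Polidoro, S.}
A geometric statement of the Harnack inequality for a degenerate Kolmogorov equation with rough coefficients.
arXiv:1801.03847.

\bibitem{AGI}
{\sc Anceschi, F., Guerand, J., and Isernia, T.}
Higher gradient integrability for nonlinear ultraparabolic equations.
arXiv:2612.11010.

\bibitem{AN}
{\sc Auscher, P., and Niebel, L.}
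Kinetic Sobolev spaces.
arXiv:2603.17491.

\bibitem{Bony}
{\sc Bony, J.-M.}
Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es.
{\em Ann. Inst. Fourier 19} (1969), 277--304.

\bibitem{BB}
{\sc Bourgain, J., and Brezis, H.}
New estimates for elliptic equations and Hodge type systems.
{\em J. Eur. Math. Soc. 9} (2007), 277--315.

\bibitem{CMS}
{\sc Citti, G., Manfredini, M., and Sire, Y.}
H\"older regularity for weak solutions of H\"ormander type operators.
arXiv:2212.12946.

\bibitem{DH}
{\sc Dietert, H., and Hirsch, J.}
Regularity for rough hypoelliptic equations.
arXiv:2209.08077.

\bibitem{DMNZ}
{\sc Dietert, H., Mouhot, C., Niebel, L., and Zacher, R.}
Critical trajectories in kinetic geometry.
arXiv:2508.14868.

\bibitem{DNZ}
{\sc Dietert, H., Niebel, L., and Zacher, R.}
Nonlinear kinetic diffusion equations with $p$-growth.
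arXiv:2605.18521.

\bibitem{FLW}
{\sc Franchi, B., Lu, G., and Wheeden, R.~L.}
Representation formulas and weighted Poincar\'e inequalities for H\"ormander vector fields.
{\em Ann. Inst. Fourier 45} (1995), 577--604.

\bibitem{GIMV}
{\sc Golse, F., Imbert, C., Mouhot, C., and Vasseur, A.~F.}
Harnack inequality for kinetic Fokker--Planck equations with rough coefficients and application to the Landau equation.
{\em Ann. Sc. Norm. Super. Pisa Cl. Sci. 19} (2019), 253--295.

\bibitem{GM}
{\sc Guerand, J., and Mouhot, C.}
Quantitative De Giorgi methods in kinetic theory.
{\em J. \'Ec. polytech. Math. 9} (2022), 1159--1181.

\bibitem{He}
{\sc Hedberg, L.~I.}
On certain convolution inequalities.
{\em Proc. Amer. Math. Soc. 36} (1972), 505--510.

\bibitem{HW}
{\sc Hedberg, L.~I., and Wolff, T.~H.}
Thin sets in nonlinear potential theory.
{\em Ann. Inst. Fourier 33} (1983), 161--187.

\bibitem{J}
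{\sc Jerison, D.}
The Poincar\'e inequality for vector fields satisfying H\"ormander's condition.
{\em Duke Math. J. 53} (1986), 503--523.

\bibitem{Kr}
{\sc Krener, A.~J.}
A generalization of Chow's theorem and the bang-bang theorem to nonlinear control problems.
{\em SIAM J. Control 12} (1974), 43--52.

\bibitem{Moser}
{\sc Moser, J.}
A Harnack inequality for parabolic differential equations.
{\em Comm. Pure Appl. Math. 17} (1964), 101--134.

\bibitem{NSW}
{\sc Nagel, A., Stein, E.~M., and Wainger, S.}
Balls and metrics defined by vector fields I: Basic properties.
{\em Acta Math. 155} (1985), 103--147.

\bibitem{NZ}
{\sc Niebel, L., and Zacher, R.}
On a kinetic Poincar\'e inequality and beyond.
{\em J. Funct. Anal. 289} (2025), 110899.

\bibitem{NZ2}
{\sc Niebel, L., and Zacher, R.}
A trajectorial interpretation of Moser's proof of the Harnack inequality.
Preprint (2022).

\bibitem{St1}
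{\sc Stolyarov, D.}
Fractional integration of summable functions: Maz'ya's $\Phi$-inequalities.
arXiv:2109.08014.

\bibitem{St2}
{\sc Stolyarov, D.}
Anisotropic Bourgain--Brezis inequalities.
arXiv:2608.21135.

\bibitem{SS}
{\sc Stovall, B., and Street, B.}
Coordinates adapted to vector fields: canonical coordinates.
{\em Geom. Funct. Anal. 28} (2018), 1780--1862. arXiv:1709.04528.

\bibitem{Su}
{\sc Sussmann, H.~J.}
Some properties of vector field systems that are not altered by small perturbations.
{\em J. Differential Equations 20} (1976), 292--315.

\end{thebibliography}
\end{document}
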